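\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\car}{\mathbf{1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\esp}{{\mathbb E}}
\newcommand{\pro}{{\mathbb P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]
\title[Asymptotic ergodicity without a Minami estimate]{Asymptotic
  ergodicity of localized eigenvalues without a Minami estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
  Consider a random Schr\"odinger operator in the localized phase whose
  integrated density of states is log-H\"older continuous of every
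  order. We show that its unfolded eigenvalues are asymptotically
  ergodic, with a Poisson limit, if and only if the eigenvalues in
  infinite volume are almost surely simple. This removes the Minami
  estimate from a theorem of F.~Klopp and weakens its Wegner estimate.
  We also show that, almost surely, all the eigenvalues of the
  continuous Anderson model are simple. For this model, in any
  dimension, we thus obtain asymptotic ergodicity, and Poisson
  statistics at almost every energy, in the whole localization region.
  Lattice models with singular distributions are covered as well.
  \vskip.4cm\noindent\textsc{R\'esum\'e.}
  Dans la phase localis\'ee, sous une faible hypoth\`ese de r\'egularit\'e
  de la densit\'e d'\'etats int\'egr\'ee, l'ergodicit\'e asymptotique avec
  limite poissonnienne \'equivaut \`a la simplicit\'e presque s\^ure des
  valeurs propres. Nous \'etablissons cette simplicit\'e, \`a toute
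  \'energie, pour le mod\`ele d'Anderson continu.
\end{abstract}
\setcounter{section}{-1}
\maketitle

\section{Introduction}
Our guiding example is the continuous Anderson model on $L^2(\R^d)$,
\begin{equation}\label{eq:model}
  H_\omega=-\Delta+\sum_{k\in\Z^d}\omega_k\,u(\cdot-k),
\end{equation}
in which
\begin{itemize}
\item $u\geq0$ is bounded, has compact support, and is bounded below by
  a positive constant on some ball;
\item the couplings $\omega_k$ are i.i.d., bounded, and have a bounded
  density.
\end{itemize}
Two facts about this model are classical.
\begin{itemize}
\item Its integrated density of states $N$ is locally Lipschitz
  continuous~\cite{CHK}.
\item It has an open region of complete localization, which includes
  the energies near the bottom of the spectrum
  (see~\cite{GK01,GK04,GK06}).
\end{itemize}
Let $\Lambda_L$ be the cube of center $0$ and side $2L+1$. Let
$(E_n(\omega,\Lambda_L))_n$ list, with multiplicity, the eigenvalues of
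the Dirichlet restriction $H_\omega(\Lambda_L)$. Given $J=[a,b]$ with
$N(a)<N(b)$, put $T=(N(a),N(b))$ and
\begin{equation}\label{eq:Xi}
  \Xi_L(t)=\sum_{E_n(\omega,\Lambda_L)\in J}
  \delta_{|\Lambda_L|[N(E_n(\omega,\Lambda_L))-t]},\qquad t\in T.
\end{equation}
We write $\Pi$ for the Poisson process of unit intensity on $\R$.

\begin{Th}\label{th:intro}
  Let $d\geq1$ and let $H_\omega$ be given by~\eqref{eq:model}. Let $J$
  as above lie in the region of complete localization.
  \begin{enumerate}
  \item Almost surely, every eigenvalue of $H_\omega$, in $J$ or not, is
    simple.
  \item For almost every $\omega$, if $t$ is drawn uniformly from $T$,
    then $\Xi_L(t)$ converges in law to $\Pi$ as $L\to\infty$.
  \item For Lebesgue almost every $E_0\in J$ with $N'(E_0)>0$, the
    process $\sum_n\delta_{|\Lambda_L|[E_n(\omega,\Lambda_L)-E_0]}$,
    random through $\omega$, converges in law to the Poisson process of
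    intensity $N'(E_0)$.
  \end{enumerate}
\end{Th}

Property (2) is the asymptotic ergodicity that Minami~\cite{Mi07,Mi11}
conjectured for the lattice model. Klopp~\cite[Theorem 1.1]{Kl} proved
it in the localized phase of operators that obey both a Wegner and a
Minami estimate. Germinet and Klopp~\cite{GKl13} then sharpened its local
version, for models obeying the same two estimates.

The Minami estimate~\cite{Mi96} is the restrictive hypothesis. In the
continuum with $d\geq2$, the best results we know of are due to Dietlein
and Elgart~\cite{DE} (see also~\cite{CGK10} and its erratum). They prove
simplicity and Poisson statistics below an explicit energy threshold
inherent to their method. Their Poisson theorem also requires a covering
condition on $u$ and a Lipschitz density bounded from below. Simplicity
at all energies was raised, and left open, by Naboko, Nichols and
Stolz~\cite{NNS}.

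Theorem~\ref{th:intro} combines two independent results. The first,
Theorem~\ref{th:main}, says that for a general localized operator no
quantitative bound on close eigenvalues is needed: simplicity suffices,
and is necessary. The second, Theorem~\ref{th:simple}, establishes
simplicity in the continuum.

\section{The results}
Let $H_\omega=H_0+V_\omega$ act on $L^2(\R^d)$ or $\ell^2(\Z^d)$. Here
$H_0$ is $-\Delta$, possibly with a constant magnetic field. The
potential $V_\omega$ is real, $\Z^d$-ergodic and bounded by a
deterministic constant; it may contain a periodic part.

\subsection{The setting and the assumptions}
Until section~\ref{sec:simple}, $|x|$ is the maximum norm. For
$x\in\Z^d$, let $\chi_x$ be the indicator of the site $x$ or, in the
continuum, of the unit cell centered at $x$. A cube is a set
$\Lambda_\ell(y)=\{x\in\Z^d;\ |x-y|\leq\ell\}$, identified in the
continuum with the union of its cells, and $\Lambda_\ell=\Lambda_\ell(0)$.
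The restriction $H_\omega(\Lambda)$ to a cube carries Dirichlet or
periodic boundary conditions. On the lattice, Dirichlet means
truncation.

The density of states measure is
$\mu(K)=\esp\tr(\chi_0\car_K(H_\omega)\chi_0)$, and
$N(E)=\mu((-\infty,E])$. Fix a bounded open interval $I$. We use the
following standard facts (see e.g.~\cite{PF,St}). First,
\begin{equation}\label{eq:apriori}
  \tr(\chi_x\car_I(H_\omega)\chi_x)\leq C,\qquad
  \tr\car_I(H_\omega(\Lambda))\leq C|\Lambda|.
\end{equation}
Second, if $N$ is continuous at the endpoints of a compact interval $J$,
\begin{equation}\label{eq:ids}
  |\Lambda_L|^{-1}\tr\car_J(H_\omega(\Lambda_L))\to\mu(J)
  \quad\text{almost surely.}
\end{equation}
Third, let $\theta$ be a cut-off function with fixed bounds on its first
two derivatives, and let $U$ be the $1$-neighborhood of the set where it
varies. For $\varphi$ in the domain of $H_\omega$,
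\begin{equation}\label{eq:comm}
  \|[H_\omega,\theta]\varphi\|\leq
  C(\|\car_U\varphi\|+\|\car_UH_\omega\varphi\|),
\end{equation}
and the same holds for Dirichlet restrictions.

Put $P_E=\car_{\{E\}}(H_\omega)$ and let $\|\cdot\|_2$ be the
Hilbert--Schmidt norm. We make three assumptions.
\begin{description}
\item[(IAD)] For some $R_0$, the restrictions of $V_\omega$ to any
  family of cubes at mutual distances larger than $R_0$ are independent.
\item[(R)] For each $p>0$ there is $C_p$ such that
  $N(E')-N(E)\leq C_p|\log(E'-E)|^{-p}$ whenever $E,E'\in I$ and
  $0<E'-E\leq1/2$.
\item[(DL)] The spectrum in $I$ is almost surely pure point and, for
  some $\xi\in(0,1)$,
  \[
    \esp\Big(\sup_{E\in I}\|\chi_0P_E\|_2\,\|\chi_xP_E\|_2\Big)
    \leq Ce^{-|x|^\xi},\qquad x\in\Z^d.
  \]
\end{description}

\begin{Rem}\label{rem:DL}
  The correlations in (DL) are of the kind studied in~\cite{GK06}.
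  Suppose that the eigenvalues in $I$ are almost surely simple. Then
  (DL) follows from strong dynamical localization,
  \begin{equation}\label{eq:SDL}
    \esp\Big(\sup_{\tau\in\R}
    \|\chi_0e^{-i\tau H_\omega}\car_I(H_\omega)\chi_x\|\Big)
    \leq Ce^{-|x|^\xi}.
  \end{equation}
  Indeed, the spectrum is pure point by the RAGE theorem, $P_E$ is a
  strong limit of time averages of $e^{-i\tau(H_\omega-E)}$, and
  $\|\chi_0P_E\|_2\|\chi_xP_E\|_2=\|\chi_0P_E\chi_x\|$ when $P_E$ has
  rank one. The bound~\eqref{eq:SDL} holds if $\overline I$ lies in the
  region of complete localization~\cite{GK01,GK04}.
\end{Rem}

\begin{Rem}\label{rem:compare}
  In~\cite{Kl}, one works in the region of complete localization. Besides
  independence at a distance, one assumes that, for some $\rho>0$, all
  cubes $\Lambda$ and all intervals $K\subset I$, the number
  $X=\tr\car_K(H_\omega(\Lambda))$ satisfies
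  \[
    \textbf{(W)}\quad\esp X\leq C|K||\Lambda|,\qquad\qquad
    \textbf{(M)}\quad\esp[X(X-1)]\leq C(|K||\Lambda|)^{1+\rho}.
  \]
  Estimate (W) makes $N$ Lipschitz continuous, whereas (R) is implied by
  H\"older continuity of any order and allows $\mu$ to be singular.
  Estimate (M) and localization imply simplicity, by the argument of
  Klein and Molchanov~\cite{KM}. So the hypotheses of~\cite{Kl} imply
  ours, and they also imply condition (S) below.
\end{Rem}

\subsection{Macroscopic energy intervals}
From now on, $J=[a,b]\subset I$ satisfies $\mu(J)>0$, and $T$ and
$\Xi_L(t)$ are as in~\eqref{eq:Xi}. Up to an affine change of $t$, this
is the process studied in~\cite{Kl}. Here is the main theorem.

\begin{Th}\label{th:main}
  Under (IAD), (R) and (DL), the following are equivalent.
  \begin{description}
  \item[(S)] Almost surely, all eigenvalues of $H_\omega$ in $J$ are
    simple.
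  \item[(AE)] For almost every $\omega$, if $t$ is drawn uniformly from
    $T$, then $\Xi_L(t)$ converges in law to $\Pi$ as $L\to\infty$.
  \end{description}
\end{Th}

By Remark~\ref{rem:compare}, this contains~\cite[Theorem 1.1]{Kl}. As
noted there, (AE) and \cite[Proposition 4.4]{Mi07} give the exponential
law for the unfolded level spacings. That multiplicity can prevent
Poisson statistics was shown for finite rank models by Hislop and
Krishna~\cite{HK} and by Mallick and Krishna~\cite{MK}. The main point of
Theorem~\ref{th:main} is that nothing else can.

\subsection{Fixed energies}
In section~\ref{sec:centers}, we attach to each eigenvalue $E\in I$ of
$H_\omega$ a localization center $x_E\in\Z^d$ and check that its
multiplicity $m_E$ is finite. The analogue of~\eqref{eq:Xi} for the
operator on the whole space is
\[
  \Xi^f_L(t)=\sum_{E\in J,\ x_E\in\Lambda_L}
  m_E\,\delta_{|\Lambda_L|[N(E)-t]}.
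\]
To treat $H_\omega(\Lambda_L)$ at a fixed energy, we must rule out states
living near the boundary. For this we use (W), for large cubes, and
finite volume localization:
\begin{description}
\item[(FL)] There is $q$ such that, with probability tending to $1$,
  each normalized eigenfunction $\varphi$ of $H_\omega(\Lambda_L)$ with
  eigenvalue in $I$ satisfies
  $\|\chi_x\varphi\|\leq L^qe^{-|x-x_\varphi|^\xi}$ for some
  $x_\varphi\in\Lambda_L$ and all $x\in\Lambda_L$.
\end{description}
Under (W), this holds in the region of complete localization
(\cite{GKl14}; see \cite[Lemma 2.2]{Kl}).

\begin{Th}\label{th:fixed}
  Assume (IAD), (R), (DL) and (S).
  \begin{enumerate}
  \item For $\mu$-almost every $E_0\in J$, the process
    $\Xi^f_L(N(E_0))$ converges in law to $\Pi$.
  \item Assume also that the Dirichlet restrictions satisfy (W) and
    (FL). Then, for Lebesgue almost every $E_0\in J$ with $N'(E_0)>0$,
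    the process $\sum_n\delta_{|\Lambda_L|[E_n(\omega,\Lambda_L)-E_0]}$
    of their eigenvalues converges in law to the Poisson process of
    intensity $N'(E_0)$.
  \end{enumerate}
\end{Th}

We do not identify the exceptional energies. Where a Minami type estimate
is available, as in~\cite{Mi96,DE}, one reaches every energy at which $N$
has a positive derivative. Nor do we revisit the shrinking intervals
of~\cite{Kl,GKl13}.

\subsection{Simplicity of the eigenvalues}
The next two results need neither localization nor ergodicity.

\begin{Th}\label{th:simple}
  Let $u$ be as in~\eqref{eq:model} and let $V_0\in L^\infty(\R^d)$ be
  real. Let the $\omega_k$ be independent and uniformly bounded, with
  absolutely continuous laws. There is an at most countable set
  $\mathcal S\subset\R\setminus\{0\}$ such that, for each
  $s\in\R\setminus\mathcal S$, almost surely, all eigenvalues of
  \begin{equation}\label{eq:models}
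    -\Delta+sV_0+\sum_{k\in\Z^d}\omega_k\,u(\cdot-k)
  \end{equation}
  on $L^2(\R^d)$ are simple.
\end{Th}

The case $s=0$ covers~\eqref{eq:model}. We do not know whether
$\mathcal S$ can always be taken empty. On the lattice, simplicity is
Simon's theorem~\cite{Si} when the law has a density. An elementary rank
one argument, included for completeness, gives the following.

\begin{Pro}\label{pro:lattice}
  If the $V_\omega(x)$, $x\in\Z^d$, are independent and uniformly
  bounded and their laws have no atoms, then almost surely all
  eigenvalues of $-\Delta+V_\omega$ on $\ell^2(\Z^d)$ are simple.
\end{Pro}

\begin{Cor}\label{cor}
  Property (AE) and the conclusion of Theorem~\ref{th:fixed}(1) hold
  for
  \begin{enumerate}
  \item[(a)] the operator~\eqref{eq:models}, with $V_0$ $\Z^d$-periodic,
    $s\notin\mathcal S$ and couplings as in~\eqref{eq:model}, whenever
    $I$ satisfies~\eqref{eq:SDL};
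  \item[(b)] the Anderson model on $\ell^2(\Z^d)$ whose single site law
    has compact support and a distribution function that is H\"older
    continuous of some order $\alpha>0$, whenever $I$
    satisfies~\eqref{eq:SDL}; at large disorder, $J$ may contain the
    whole spectrum;
  \item[(c)] the Anderson model on $\ell^2(\Z)$ with any compactly
    supported single site law other than a point mass, for instance a
    Bernoulli law; here $J$ may always contain the whole spectrum.
  \end{enumerate}
\end{Cor}

\begin{proof}
  Simplicity follows from Theorem~\ref{th:simple} in case (a), from
  Proposition~\ref{pro:lattice} in case (b), and from the constancy of
  the Wronskian in case (c). The function $N$ is locally H\"older
  continuous, by~\cite{CHK}, \cite{CGK09} and~\cite{CKM} respectively.
  For~\eqref{eq:SDL} at large disorder see~\cite{AW,GK01}, and in case
  (c) see~\cite{GZ}. Remark~\ref{rem:DL} then gives (DL).
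\end{proof}

Parts (1) and (2) of Theorem~\ref{th:intro} follow. So does part (3),
since the Dirichlet restrictions of~\eqref{eq:model} satisfy (W) for
large cubes~\cite{Kle}.

\begin{Rem}
  In case (c), Han~\cite{Han} recently proved Poisson statistics at
  every fixed energy in the interior of the spectrum, after earlier work
  of Bourgain~\cite{Bo}. What we add in that case is the almost sure
  statement (AE). In case (b), Dolai and Krishna~\cite{DK} studied the
  eigenvalues on the scale $|\Lambda|^{-1/\alpha}$, which in general is
  not the mean spacing.
\end{Rem}

\subsection{Outline of the paper}
In section~\ref{sec:loc}, we view the pairs $(x_E,E)$ as a stationary
point process and approximate its counting function by local
quantities. We deduce that every unfolded eigenvalue is separated from
the others by an inverse power of the distance between centers. Under
(S), Lebesgue's differentiation theorem turns this into a weak Minami
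estimate at almost every $t$. Theorems~\ref{th:main} and~\ref{th:fixed}
are derived from it in section~\ref{sec:proofs}.
Section~\ref{sec:simple}, which can be read independently, contains the
proofs of simplicity.

\section{The spectrum in the localized regime}\label{sec:loc}
In this section and the next, (IAD), (R) and (DL) are in force, and we
often write $H$ for $H_\omega$.

\subsection{Localization centers}\label{sec:centers}
Put $w_E(x)=\|\chi_xP_E\|_2^2$. This is the mass at $E$ of the random
measure $K\mapsto\tr(\chi_x\car_K(H)\chi_x)$. The atoms of a random
measure can be enumerated measurably, so the quantities defined from the
$w_E$ below are measurable. Let
\[
  Y(x,y)=\sup_{E\in I}\sqrt{w_E(x)w_E(y)}.
\]
By (DL), almost surely $\sum_xY(x,y)<\infty$ for all $y$. For an
eigenvalue $E\in I$, choose $y$ with $w_E(y)>0$. Then
$m_E=\sum_xw_E(x)\leq w_E(y)^{-1}\sum_xY(x,y)^2<\infty$. Hence $w_E$
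attains its maximum on a finite set, and we let $x_E$ be the first point
of this set in lexicographic order. This choice commutes with
translations. The point process of eigenvalues and centers was
considered by Killip and Nakano~\cite{KN}.

For $A\subset\Z^d$ and a Borel set $K\subset I$, define
\[
  Z(A,K)=\sum_{E\in K,\ x_E\in A}m_E,\qquad
  F_K(x,y)=\sum_{E\in K,\ x_E=y}w_E(x).
\]

\begin{Le}\label{le:centers}
  One has $\esp Z(A,K)=|A|\,\mu(K)$ and
  $\esp F_I(x,y)\leq Ce^{-|x-y|^\xi/2}$.
\end{Le}

\begin{proof}
  The first claim is an instance of the mass transport principle. We
  have $\sum_xF_K(x,0)=Z(\{0\},K)$ and, the spectrum being pure point,
  $\sum_yF_K(0,y)=\tr(\chi_0\car_K(H)\chi_0)$. Since
  $\esp F_K(x,0)=\esp F_K(0,-x)$, these sums have the same mean.

  Next, $w_E(x)\leq w_E(x_E)$ implies $w_E(x)\leq Y(x,x_E)$. Thus
  $F_I(x,y)\leq Z(\{y\},I)Y(x,y)$. Also $F_I\leq C$
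  by~\eqref{eq:apriori}. Therefore
  $F_I(x,y)\leq[CZ(\{y\},I)Y(x,y)]^{1/2}$, and we conclude by the
  Cauchy--Schwarz inequality and (DL).
\end{proof}

In particular, a fixed $\mu$-null subset of $I$, such as $\{a,b\}$,
almost surely contains no eigenvalue. By the ergodic theorem, for each
$K$,
\begin{equation}\label{eq:erg}
  |\Lambda_L|^{-1}Z(\Lambda_L,K)\to\mu(K)\quad\text{almost surely.}
\end{equation}

\subsection{Local approximations to the counting function}
Consider a cube $Q=\Lambda_\ell(y)$ and an open interval $K=(e-h,e+h)$.
Let $n(Q,K)$ be the largest dimension of a subspace of the domain of $H$
whose nonzero elements $\varphi$ vanish outside $\Lambda_{\ell-1}(y)$ and
satisfy
\[
  \|(H-e)\varphi\|<h\|\varphi\|.
\]
Set $n(Q,\emptyset)=0$. This number depends only on the restriction of
$V_\omega$ to $Q$. It is measurable in $(\omega,e,h)$, because the
subspaces may be spanned from a countable set that is dense in the graph
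norm. The operators $H$ and $H_\omega(Q)$ agree on such $\varphi$, and no
such $\varphi$ is orthogonal to $\Ran\car_K(H_\omega(Q))$. Hence
\begin{equation}\label{eq:minmax}
  n(Q,K)\leq\tr\car_K(H_\omega(Q)).
\end{equation}
Given an integer $r\leq\ell/2$, put $\varepsilon=e^{-r^\xi/12}$ and
\[
  Q^\pm=\Lambda_{\ell\pm2r}(y),\qquad
  K^\pm=\{E;\ |E-e|<h\pm\varepsilon\},\qquad K^{++}=(K^+)^+.
\]
Let $\eta_r$ be the supremum of $\mu$ over the subintervals of $I$ of
length at most $2\varepsilon$. By (R), $\eta_r=O(r^{-p})$ for every $p$.

\begin{Le}\label{le:sandwich}
  For $r$ large and $\ell\geq2r$, there is an event $\mathcal G_{Q,r}$
  of probability at least $1-C|Q|\varepsilon$ on which
  \begin{equation}\label{eq:sandwich}
    Z(Q^-,K^-)\leq n(Q,K)\leq Z(Q^+,K^+)
  \end{equation}
  for all open intervals $K$ with $K^+\subset I$.
\end{Le}

\begin{proof}
  Sum $F_I(x,x')$ over all pairs such that $|x-x'|>r$ and at least one
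  of $x,x'$ is in $Q$. By Lemma~\ref{le:centers}, this sum has mean at
  most $C|Q|\varepsilon^4$. Let $\mathcal G_{Q,r}$ be the event that it
  is at most $\varepsilon^3$. Markov's inequality gives the bound on the
  probability.

  For the lower bound, let $\mathcal V$ be the sum of the eigenspaces
  counted by $Z(Q^-,K^-)$, and let $U$ be the complement of
  $\Lambda_{\ell-r}(y)$. The restriction of $\car_U$ to $\mathcal V$ has
  Hilbert--Schmidt norm at most $\varepsilon^{3/2}$. Take a cut-off
  $0\leq\theta\leq1$ equal to $1$ on $\Lambda_{\ell-2}(y)$ and to $0$
  outside $\Lambda_{\ell-1}(y)$. If $\varphi\in\mathcal V$ is
  normalized, then $H\varphi\in\mathcal V$ and $\|H\varphi\|\leq C$.
  So~\eqref{eq:comm} gives, for $r$ large,
  \begin{equation}\label{eq:cut}
    \|(H-e)\theta\varphi\|\leq h-\varepsilon+C\varepsilon^{3/2}
    <h(1-\varepsilon^{3/2})\leq h\|\theta\varphi\|,
  \end{equation}
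  where we used $h\leq|I|$. Thus
  $n(Q,K)\geq\dim\theta\mathcal V=\dim\mathcal V$.

  Suppose the upper bound fails. Then some normalized $\varphi$
  supported in $Q$ satisfies $\|(H-e)\varphi\|<h$ and is orthogonal to
  all eigenspaces counted by $Z(Q^+,K^+)$. It follows that
  \[
    \|\car_{K^+}(H)\varphi\|^2
    =\sum_{E\in K^+,\ x_E\notin Q^+}\|P_E\varphi\|^2
    \leq\sum_{x\in Q,\ x'\notin Q^+}F_I(x,x')\leq\varepsilon^3.
  \]
  By the spectral theorem,
  $\|(H-e)\varphi\|^2\geq(h+\varepsilon)^2(1-\varepsilon^3)
  \geq h^2+\varepsilon^2-C\varepsilon^3$. For $r$ large this exceeds
  $h^2$, a contradiction.
\end{proof}

For $r$ large and an open interval $K\subset J$,
Lemma~\ref{le:centers} yields, for all $p$,
\begin{equation}\label{eq:error}
  \pro(\mathcal G_{Q,r}^c)+\esp\big[Z(Q^+,K^{++})-Z(Q^-,K^-)\big]
  \leq C_p|Q|\Big(\frac r\ell\,\mu(K)+r^{-p}\Big).
\end{equation}
By~\eqref{eq:sandwich}, this also bounds $\pro(n(Q,K)\neq Z(Q,K))$.

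\subsection{A substitute for the Minami estimate}
For an eigenvalue $E\in J$, let
\[
  \iota(E)=\inf_{E'}\ |N(E)-N(E')|\,(1+|x_E-x_{E'}|)^{4d},
\]
where $E'$ runs over the eigenvalues in $J$ different from $E$.

\begin{Le}\label{le:isolated}
  Almost surely, $\iota(E)>0$ for all eigenvalues $E\in J$.
\end{Le}

\begin{proof}
  By covariance, it is enough to treat eigenvalues with $x_E=0$. For
  $y\in\Z^d$ with $|y|$ large, put $h=|y|^{-4d}$. Let $\mathcal A_y$ be
  the event that there are eigenvalues $E,E'\in(a,b)$ with $x_E=0$,
  $x_{E'}=y$ and $|N(E)-N(E')|\leq h$. Such a pair lies in one of the
  open intervals
  \[
    K_i=\{e\in(a,b);\ |N(e)-ih|<2h\},\qquad i\in\Z.
  \]
  At most $C/h$ of these are nonempty, and $\mu(K_i)\leq4h$.

  Take $r=\lfloor|y|/10\rfloor$, $Q=\Lambda_{2r}(0)$ and
  $Q'=\Lambda_{2r}(y)$. On
  $\mathcal A_y\cap\mathcal G_{Q,r}\cap\mathcal G_{Q',r}$, the lower
  bound in~\eqref{eq:sandwich} shows that, for some $i$, both
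  $n(Q,K_i^+)\geq1$ and $n(Q',K_i^+)\geq1$. For fixed $i$, these two
  events are independent by (IAD). By the upper bound
  in~\eqref{eq:sandwich}, each has probability at most
  $C|Q|\varepsilon+|Q^+|(4h+2\eta_r)\leq C|y|^dh$. Therefore
  \[
    \pro(\mathcal A_y)\leq C|Q|\varepsilon+Ch^{-1}(|y|^dh)^2
    \leq C|y|^{-2d}.
  \]
  By the Borel--Cantelli lemma, only finitely many $\mathcal A_y$ occur.
  Each site is the center of finitely many eigenvalues in $J$. So all
  but finitely many terms in the infimum defining $\iota(E)$ are at
  least $1$.

  It remains to see that no term vanishes. If $N(E)=N(E')$ with
  $E\neq E'$, then $E$ lies in one of the countably many maximal
  nontrivial subintervals of $J$ on which $N$ is constant. As $\mu$ has
  no atoms in $I$, their union is $\mu$-null. Almost surely, it contains
  no eigenvalue.
\end{proof}

For a bounded set $B\subset\R$, define the energy window
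\[
  K_L(t,B)=\{E\in(a,b);\ |\Lambda_L|(N(E)-t)\in B\}.
\]
If $B$ is an open interval, so is $K_L(t,B)$. The image of $\mu|_J$ under
$N$ is Lebesgue measure on $T$. Hence
\begin{equation}\label{eq:window}
  \mu(K_L(t,B))\leq|B|/|\Lambda_L|,
\end{equation}
with equality for $L$ large if $t\in T$.

\begin{Pro}\label{pro:minami}
  Assume (S). There is a set $T_0\subset T$ of full Lebesgue measure
  with the following property. For $t\in T_0$, $B$ bounded and open,
  $K=K_L(t,B)$ and $Q=\Lambda_{\lfloor L^{1/5}\rfloor}$,
  \[
    \esp\big[Z(Q,K)\,\car_{Z(Q,K)\geq2}\big]=o(|Q|/|\Lambda_L|)
    \quad\text{as }L\to\infty.
  \]
\end{Pro}

\begin{proof}
  For $m\geq1$, define a measure on $T$ by
  \[
    \nu_m(A)=\esp\,\#\{E\in J;\ x_E=0,\ \iota(E)\leq1/m,\ N(E)\in A\}.
  \]
  By Lemma~\ref{le:centers}, $\nu_m(A)\leq|A|$, so $\nu_m$ has a density
  $g_m$. These densities decrease with $m$. By Lemma~\ref{le:isolated}
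  and dominated convergence, $\nu_m(T)\to0$. Thus $g_m\to0$ almost
  everywhere. Let $T_0$ be the set of $t$ that are Lebesgue points of
  every $g_m$ and satisfy $g_m(t)\to0$.

  Let $B\subset[-R,R]$ and fix $m$. Suppose $Z(Q,K)\geq2$. By (S), each
  eigenvalue $E$ counted by $Z(Q,K)$ is accompanied by a different one,
  so
  \[
    \iota(E)\leq2R\,|\Lambda_L|^{-1}(1+2L^{1/5})^{4d}.
  \]
  This is less than $1/m$ for $L$ large. By covariance, the expectation
  to be estimated is then at most
  \[
    |Q|\,\nu_m\big(t+|\Lambda_L|^{-1}[-R,R]\big)
    =2R\,\frac{|Q|}{|\Lambda_L|}\,(g_m(t)+o(1)).
  \]
  Let $L\to\infty$ and then $m\to\infty$.
\end{proof}

\begin{Rem}
  Controlling eigenvalues with distant centers by independence is a
  familiar step in dimension one~\cite{Kl14,Bo}. There, nearby centers
  are handled by quantitative one-dimensional arguments. Dietlein and
  Elgart~\cite{DE} pass from a level spacing bound to a bound at a given
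  energy by shifting all the couplings. Here, (S) and the differentiation
  theorem take the place of these two quantitative steps.
\end{Rem}

\section{The proofs of Theorems~\ref{th:main} and~\ref{th:fixed}}
\label{sec:proofs}
Throughout this section,
\[
  \Lambda=\Lambda_L,\qquad\ell=\lfloor L^{1/5}\rfloor,\qquad
  r=\lfloor L^{1/10}\rfloor.
\]
Let $\mathcal B$ be the countable family of finite unions of bounded open
intervals with rational endpoints. We rely on Kallenberg's criterion
\cite[Proposition 3.22]{Re}: point processes $\zeta_L$ on $\R$ converge
in law to $\Pi$ if, for all $B\in\mathcal B$, the mean of $\zeta_L(B)$
tends to $|B|$ and the probability that $\zeta_L(B)=0$ tends to
$e^{-|B|}$.

We call $J'$ an \emph{inner interval} if $J'=J\cap N^{-1}(T')$ for a
compact interval $T'\subset T$ with rational endpoints. Inner intervals
are compact subsets of $(a,b)$ and exhaust $J$ up to a $\mu$-null set.

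The theorems rest on three lemmas, proved below.

\begin{Le}\label{le:transfer}
  Almost surely, for all $B\in\mathcal B$,
  \[
    \int_T|\Xi_L(t)(B)-\Xi_L^f(t)(B)|\,dt\to0
    \quad\text{and}\quad\int_T\Xi_L(t)(B)\,dt\to|B||T|.
  \]
\end{Le}

\begin{Le}\label{le:void}
  Assume (S). For $t\in T_0$ and $B\in\mathcal B$, one has
  $\pro(\Xi_L^f(t)(B)=0)\to e^{-|B|}$.
\end{Le}

\begin{Le}\label{le:as}
  Assume (S). For $B\in\mathcal B$, almost surely,
  \[
    v_L:=|\{t\in T;\ \Xi_L^f(t)(B)\geq1\}|\to|T|(1-e^{-|B|}).
  \]
\end{Le}

\subsection{The proof of Theorem~\ref{th:main}}
The counts are integers. So, by Lemma~\ref{le:transfer}, the set of $t$
where $\Xi_L(t)(B)\neq\Xi^f_L(t)(B)$ has measure tending to $0$. Under
(S), Lemmas~\ref{le:transfer} and~\ref{le:as} thus verify Kallenberg's
criterion for almost every $\omega$. This is (AE).

Conversely, assume (AE) and take $B=(0,\beta)$ with $\beta>0$ rational.
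Almost surely, $|\{t\in T;\ \Xi_L(t)(B)=1\}|\to|T|\beta e^{-\beta}$. With
Lemma~\ref{le:transfer}, this gives
\[
  \int_T\Xi^f_L(t)(B)\,\car_{\Xi^f_L(t)(B)\geq2}\,dt
  \to|T|\beta(1-e^{-\beta})\leq|T|\beta^2.
\]
Fix an inner interval $J'$, and let $\sigma$ be the mean number of
multiple eigenvalues in $J'$ with center $0$. For $L$ large, each multiple
eigenvalue in $J'$ with center in $\Lambda$ contributes at least
$\beta/|\Lambda|$ to the integral. The ergodic theorem yields
$\beta\sigma\leq|T|\beta^2$. Letting $\beta\to0$, we get $\sigma=0$. As
$J'$ is arbitrary, (S) follows.\qed

\subsection{The proof of Lemma~\ref{le:transfer}}
By additivity, we may take $B=(\beta,\beta')$. By the Borel--Cantelli
lemma, almost surely $\mathcal G_{\Lambda,r}$ occurs for all large $L$.
Then, by~\eqref{eq:minmax} and~\eqref{eq:sandwich},
\[
  z_L(t):=Z(\Lambda^-,K_L(t,B)^-)
  \leq\min\big(\Xi_L(t)(B),\,\Xi^f_L(t)(B)\big)
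\]
for all $t\in T$. Each eigenvalue is counted for a set of $t$ of measure
at most $|B|/|\Lambda|$. By~\eqref{eq:ids} and~\eqref{eq:erg}, the
integrals over $T$ of $\Xi_L(t)(B)$ and of $\Xi^f_L(t)(B)$ therefore have
upper limit at most $|B||T|$. So it suffices to show that
$\liminf\int_Tz_L\geq|B||T|$.

Let $J'$ be an inner interval and $E\in J'$. If $L$ is large and
\[
  \beta+|\Lambda|\eta_r<|\Lambda|(N(E)-t)<\beta'-|\Lambda|\eta_r,
\]
then $t\in T$ and $[E-\varepsilon,E+\varepsilon]\subset K_L(t,B)$, that
is, $E\in K_L(t,B)^-$. Since $|\Lambda|\eta_r\to0$, we obtain
from~\eqref{eq:erg}
\[
  \int_Tz_L(t)\,dt\geq(|B|-2|\Lambda|\eta_r)\,
  \frac{Z(\Lambda^-,J')}{|\Lambda|}\to|B|\,\mu(J').
\]
Finally, $\mu(J')$ can be taken arbitrarily close to $|T|$.\qed

\subsection{The proof of Lemma~\ref{le:void}}
As in~\cite{Mi96,GKl14,Kl}, we split $\Lambda$ into independent pieces.
Choose translates $Q_1,\dots,Q_M\subset\Lambda$ of $Q=\Lambda_\ell$, at
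mutual distances larger than $R_0$, with
$M|Q|/|\Lambda|=1-O(L^{-1/5})$. Let $(B_i)_i$ be the connected components
of $B$, and put
\[
  X_j(t)=\sum_in(Q_j,K_L(t,B_i)).
\]
The random functions $X_1,\dots,X_M$ are independent and have the same
law. Apply~\eqref{eq:error}, with $p$ large, and~\eqref{eq:window}. We
get, uniformly in $t\in T$,
\begin{equation}\label{eq:block}
  \pro\big(X_j(t)\neq Z(Q_j,K_L(t,B))\big)
  \leq CL^{-1/10}|Q|/|\Lambda|.
\end{equation}
Moreover, $\esp Z(\Lambda\setminus\bigcup_jQ_j,K_L(t,B))\leq CL^{-1/5}$.
Hence
\begin{equation}\label{eq:sum}
  \sup_{t\in T}\pro\Big(\Xi_L^f(t)(B)\neq\sum_jX_j(t)\Big)
  \leq CL^{-1/10}.
\end{equation}

Now let $t\in T_0$ and $Z=Z(Q,K_L(t,B))$. For $L$ large,
$\esp Z=|B||Q|/|\Lambda|$. Since
$Z-Z\car_{Z\geq2}\leq\car_{Z\geq1}\leq Z$,
Proposition~\ref{pro:minami} and~\eqref{eq:block} give
$\pro(X_j(t)\geq1)=(|B|+o(1))|Q|/|\Lambda|$. By independence,
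\[
  \pro\Big(\sum_jX_j(t)=0\Big)
  =\Big(1-(|B|+o(1))\frac{|Q|}{|\Lambda|}\Big)^M\to e^{-|B|}.
\]
The lemma follows from~\eqref{eq:sum}.\qed

\subsection{The proof of Lemma~\ref{le:as}}
Following the scheme of~\cite{Kl}, we treat a polynomial subsequence and
then interpolate. By Lemma~\ref{le:void} and dominated convergence,
$\esp v_L\to|T|(1-e^{-|B|})$.

Let $A_j=\{t\in T;\ X_j(t)\geq1\}$ and $v_L'=|\bigcup_jA_j|$.
By~\eqref{eq:sum}, $\esp|v_L-v'_L|\leq CL^{-1/10}$. If $t\in A_j$, then
$H_\omega(Q_j)$ has an eigenvalue in $K_L(t,B)$, by~\eqref{eq:minmax}.
So~\eqref{eq:apriori} gives $|A_j|\leq C|Q|/|\Lambda|$. Resampling one of
the independent sets $A_j$ thus changes $v'_L$ by at most
$C|Q|/|\Lambda|$. By the Efron--Stein inequality,
\[
  \operatorname{Var}v_L'\leq CM(|Q|/|\Lambda|)^2\leq CL^{-4d/5}.
\]
Consequently, $\esp|v_L-\esp v_L|\leq CL^{-1/10}$. This is summable along
$L_k=k^{20}$, which proves the lemma along this subsequence.

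The number $v_L$ is the measure of the part of $T$ covered by the sets
$N(E)-|\Lambda_L|^{-1}B$, for $E\in J$ and $x_E\in\Lambda_L$. Let
$L_k\leq L\leq L_{k+1}$ and $c=|\Lambda_{L_k}|/|\Lambda_L|$. Then
\[
  |v_L-v_{L_k}|\leq
  |B|\,\frac{Z(\Lambda_{L_{k+1}},J)-Z(\Lambda_{L_k},J)}{|\Lambda_{L_k}|}
  +|B\,\triangle\,cB|\,\frac{Z(\Lambda_{L_k},J)}{|\Lambda_{L_k}|}.
\]
As $L_{k+1}/L_k\to1$, both terms tend to $0$ almost surely,
by~\eqref{eq:erg}.\qed

\subsection{The proof of Theorem~\ref{th:fixed}}
For $t\in T$ and $L$ large, $\esp\,\Xi^f_L(t)(B)=|B|$. By
Lemma~\ref{le:void} and Kallenberg's criterion, $\Xi^f_L(t)$ converges in
law to $\Pi$ for every $t\in T_0$. Since $N(E_0)\in T_0$ for $\mu$-almost
every $E_0\in J$, this proves (1).

Under (W), $\mu=N'(E)\,dE$ on $I$. To prove (2), we may thus assume that
$t=N(E_0)\in T_0$ and $0<N'(E_0)<\infty$. The nondecreasing functions
$x\mapsto|\Lambda|(N(E_0+x/|\Lambda|)-t)$ converge locally uniformly to
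$x\mapsto N'(E_0)x$. So it suffices to show that $\Xi_L(t)$ converges in
law to $\Pi$. This follows from the convergence of $\Xi^f_L(t)$ once we
know that, for each bounded open interval $B$ and $K=K_L(t,B)$,
\begin{equation}\label{eq:goal}
  \pro\big(\tr\car_K(H_\omega(\Lambda))\neq Z(\Lambda,K)\big)\to0.
\end{equation}
Note that $|K^+|\leq C/|\Lambda|$, because $N'(E_0)>0$.

There is a family of $O((L/r)^{d-1})$ cubes
$Q=\Lambda_{4r}(y)\subset\Lambda$ such that, for each
$x\in\Lambda\setminus\Lambda^-$, one of them contains
$\Lambda_{2r}(x)\cap\Lambda$. To obtain $y$, round $x$ to $r\Z^d$ and
project onto $\Lambda_{L-4r}$. By (W), the probability that one of these
$H_\omega(Q)$ has an eigenvalue in $K^+$ is $O(r/L)$. Discard this event,
and the event on which the bound in (FL) fails.

Take an orthonormal basis of $\Ran\car_K(H_\omega(\Lambda))$ made of
eigenfunctions $\varphi$. For $L$ large, the sum over this basis of the
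squared norms of $\varphi$ outside $\Lambda_r(x_\varphi)$ is at most
$CL^{2d+2q}e^{-2r^\xi}\leq\varepsilon^3$.

Suppose that $x_\varphi\notin\Lambda^-$ for one of them, with eigenvalue
$E\in K$, and let $Q$ be the cube associated with $x_\varphi$. Let
$\theta$ equal $1$ on $\Lambda_{2r-2}(x_\varphi)$ and $0$ outside
$\Lambda_{2r-1}(x_\varphi)$. Then $\theta\varphi$ is in the domain of the
Dirichlet operator $H_\omega(Q)$. By~\eqref{eq:comm},
$\|(H_\omega(Q)-E)\theta\varphi\|\leq C\varepsilon^{3/2}
<\varepsilon\|\theta\varphi\|$. So $H_\omega(Q)$ has an eigenvalue in
$K^+$, which we excluded.

Thus all the $x_\varphi$ lie in $\Lambda^-$. The
computation~\eqref{eq:cut} now applies to
$\mathcal V=\Ran\car_K(H_\omega(\Lambda))$, with $K^+$ in place of $K$.
It gives $\dim\mathcal V\leq n(\Lambda,K^+)$. On
$\mathcal G_{\Lambda,r}$, we conclude from~\eqref{eq:minmax}
and~\eqref{eq:sandwich} that
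\[
  Z(\Lambda^-,K^-)\leq\tr\car_K(H_\omega(\Lambda))
  \leq Z(\Lambda^+,K^{++}).
\]
The number $Z(\Lambda,K)$ obeys the same bounds. By~\eqref{eq:error},
applied to the cube $\Lambda$, the two bounds coincide with probability
tending to $1$. This proves~\eqref{eq:goal}.\qed

\section{The proofs of Theorem~\ref{th:simple} and
  Proposition~\ref{pro:lattice}}\label{sec:simple}
In dimension one, eigenvalues are always simple, so we take $d\geq2$ in
Theorem~\ref{th:simple}. Now $|x|$ is the Euclidean norm, and
$u_k=u(\cdot-k)$. We use unique continuation in its usual form: if $W$ is
bounded, a solution $\psi\in H^2(\R^d)$ of $\Delta\psi=W\psi$ that
vanishes on a ball is zero.

Call a compact operator $\Gamma$ \emph{degenerate} if it has a nonzero
eigenvalue of algebraic multiplicity at least two. Suppose $\Gamma$ has
no eigenvalue of modulus $\epsilon>0$. Let $p_\epsilon(\Gamma;\cdot)$ be
the monic polynomial whose roots, with multiplicity, are the eigenvalues
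of modulus larger than $\epsilon$. Let $D_\epsilon(\Gamma)$ be its
discriminant, taken to be $1$ in degree less than two. By the Riesz
projection formula, on the open set of such $\Gamma$, the degree of
$p_\epsilon$ is locally constant, and its coefficients and $D_\epsilon$
are holomorphic. In particular, the degenerate operators form a Borel
set.

Fix integers $S\geq1$ and $M$ such that $|\omega_k|<M$ for all $k$, almost
surely. Give $\mathcal X=(-M,M)^{\Z^d\setminus\{0\}}$ the product
topology. For $|s|<S$ and $\omega'\in\mathcal X$, put
\[
  H'=-\Delta+sV_0+\sum_{k\neq0}\omega_ku_k,\qquad
  \Gamma_{s,\omega'}(z)=\sqrt u\,(H'-z)^{-1}\sqrt u.
\]
Choose $\kappa_0>0$ such that $H'+\kappa_0^2\geq1$ for all these $s$ and
$\omega'$. The Birman--Schwinger operator $\Gamma_{s,\omega'}(z)$ is
compact, and holomorphic in
$z\in\Omega_0:=\C\setminus[-\kappa_0^2,\infty)$. It is nonnegative for
$z<-\kappa_0^2$.

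We first show that it is not degenerate far below the spectrum. We then
carry this information through the complex plane to the real axis.

\begin{Le}\label{le:below}
  Fix $\kappa>\kappa_0$. Almost surely, $\Gamma_{0,\omega'}(-\kappa^2)$
  is not degenerate.
\end{Le}

\begin{Le}\label{le:s}
  Let $\kappa>\kappa_0$. If $\Gamma_{0,\omega'}(-\kappa^2)$ is not
  degenerate, then $\Gamma_{s,\omega'}(-\kappa^2)$ is degenerate for at
  most countably many $s\in(-S,S)$.
\end{Le}

\begin{Le}\label{le:scarce}
  Let $\Gamma(z)$ be a holomorphic family of compact operators on a
  connected open set $\Omega\subset\C$. Suppose that $\Gamma(z)$ is not
  degenerate for $z$ in a subset of $\Omega\cap\R$ of positive Lebesgue
  measure. Then $\Gamma(z)$ is degenerate for at most countably many
  $z\in\Omega$.
\end{Le}

\begin{Le}\label{le:boundary}
  Let $\Gamma(z)$, $\operatorname{Im}z>0$, be a holomorphic family of
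  compact operators, degenerate for at most countably many $z$. Suppose
  it has a nontangential limit $\Gamma(E)$ in norm at almost every
  $E\in\R$. Then, for almost every $E$, $\Gamma(E)$ is not degenerate.
\end{Le}

\begin{Rem}
  For matrices, the last two lemmas follow from the analyticity of a
  single discriminant and a boundary uniqueness theorem. Arguments of
  this kind are used for finite rank models in~\cite{NNS,MK}. In infinite
  rank there is no global discriminant, as eigenvalues may be absorbed at
  $0$. Lemma~\ref{le:scarce} deals with this by subharmonicity. It is a
  variant of the scarcity and Oka--Nishino theorems for analytic
  multifunctions (see~\cite{Au}).
\end{Rem}

\subsection{The proof of Theorem~\ref{th:simple}}
Let $\pi(s)$ be the measure, for $\pro\otimes d\kappa$, of the set of
$(\omega',\kappa)\in\mathcal X\times(\kappa_0,\kappa_0+1)$ such that
$\Gamma_{s,\omega'}(-\kappa^2)$ is degenerate. By Lemma~\ref{le:below},
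$\pi(0)=0$. By Lemmas~\ref{le:below} and~\ref{le:s} and Fubini's theorem,
$\int\pi\,dm=0$ for every probability measure $m$ on $(-S,S)$ without
atoms. Every uncountable Borel set carries such a measure. So the Borel
set $\{\pi>0\}$ is at most countable. Let $\mathcal S$ be the union of
these sets over $S$.

Fix $s\notin\mathcal S$ and $S>|s|$. For almost every $\omega'$,
Lemma~\ref{le:scarce} applies to $\Gamma=\Gamma_{s,\omega'}$ on
$\Omega_0$. Fix such an $\omega'$.

A holomorphic function on the upper half plane with trace class values
and nonnegative imaginary part has nontangential limits in
Hilbert--Schmidt norm almost everywhere~\cite{Na}. This applies to
$\sqrt u\,\car_{(-n,n)}(H')(H'-z)^{-1}\sqrt u$, since
$\sqrt u\,\car_{(-n,n)}(H')$ is Hilbert--Schmidt. The rest of $\Gamma(z)$
is holomorphic across $(-n,n)$. As $n$ is arbitrary,
Lemma~\ref{le:boundary} applies. Hence there is a Lebesgue null Borel set
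$\mathcal N$, which we take to contain the eigenvalues of $H'$, outside
which $\Gamma(E+i0)$ exists and is not degenerate.

We finish with the criterion of~\cite[Section 2]{NNS}, whose proof we
recall. Spectral averaging, as stated there, reads
\[
  \int_\R\|\car_{\mathcal N}(H'+\lambda u)\sqrt u\,f\|^2
  \frac{d\lambda}{1+\lambda^2}\leq|\mathcal N|\,\|f\|^2=0,
  \qquad f\in L^2(\R^d).
\]
So $\sqrt u\,\car_{\mathcal N}(H'+\lambda u)=0$ for almost every
$\lambda\neq0$. Take such a $\lambda$, and let $(H'+\lambda u)\psi=E\psi$
with $\psi\neq0$. By unique continuation, $\sqrt u\,\psi\neq0$. Therefore
$E\notin\mathcal N$. For $y>0$,
\[
  \sqrt u\,\psi=-\lambda\,\Gamma(E+iy)\sqrt u\,\psi
  -iy\sqrt u\,(H'-E-iy)^{-1}\psi.
\]
The last term tends to $0$ with $y$, as $E$ is not an eigenvalue of $H'$.
Thus $\psi\mapsto\sqrt u\,\psi$ injects the eigenspace into
$\ker(\Gamma(E+i0)+1/\lambda)$, which has dimension at most one. Since
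$\omega_0$ is independent of $\omega'$ and has a density, we may take
$\lambda=\omega_0$ almost surely.\qed

\subsection{The proof of Lemma~\ref{le:below}}
The idea is that, seen from a distant site, an eigenspace looks
one-dimensional. The coupling at that site must then split the
eigenvalue. Put $q_k(\psi)=\int u_k|\psi|^2$.

\begin{Le}\label{le:far}
  Let $W$ be real, bounded and compactly supported. Let $\mathcal E$ be a
  subspace of $\ker(-\Delta+W+\kappa^2)\subset L^2(\R^d)$ of dimension at
  least two. Then, for some $k$, the form $q_k$ is not a multiple of
  $q_0$ on $\mathcal E$.
\end{Le}

\begin{proof}
  Each $\psi\in\mathcal E$ equals $G*f$, where $f=-W\psi$ and $G$ is the
  kernel of $(-\Delta+\kappa^2)^{-1}$. Define the entire function
  \[
    \Phi_\psi(\zeta)=\int e^{\kappa\zeta\cdot y}f(y)\,dy,
    \qquad\zeta\in\C^d.
  \]
  We first check a version of Rellich's lemma: if $\Phi_\psi$ vanishes on
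  the real unit sphere, then $\psi=0$. For $d\geq2$, the quadric
  $\{\zeta\cdot\zeta=1\}$ is a connected complex manifold, in which the
  real sphere is totally real of maximal dimension. So $\Phi_\psi$
  vanishes on the quadric. The gradient of $\zeta\cdot\zeta$ does not
  vanish there, so $\Phi_\psi(\zeta)/(1-\zeta\cdot\zeta)$ is entire. In
  other words, the Fourier transform of $f$ divided by the symbol of
  $-\Delta+\kappa^2$ is entire. By~\cite[Theorem 7.3.2]{Ho}, the equation
  $(-\Delta+\kappa^2)\phi=f$ then has a compactly supported solution. Its
  only tempered solution is $\psi$. Thus $\psi$ has compact support, and
  $\psi=0$ by unique continuation.

  Pick $\psi_1\in\mathcal E$ and a real unit vector $\vartheta$ with
  $\Phi_{\psi_1}(\vartheta)\neq0$. As $\dim\mathcal E\geq2$, there is a
  nonzero $\psi_2\in\mathcal E$ with $\Phi_{\psi_2}(\vartheta)=0$. Let
  $k\to\infty$ in $\Z^d$ with $k/|k|\to\vartheta$. Since
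  $G(x)\sim c|x|^{-(d-1)/2}e^{-\kappa|x|}$ at infinity, we have
  $G(k+x)/G(k)\to e^{-\kappa\vartheta\cdot x}$ locally uniformly in $x$.
  Hence, for $\psi\in\mathcal E$,
  \[
    \frac{q_k(\psi)}{G(k)^2}\to|\Phi_\psi(\vartheta)|^2
    \int u(x)e^{-2\kappa\vartheta\cdot x}\,dx.
  \]
  If every $q_k$ were a multiple of $q_0$, we would have
  $q_k(\psi_1)q_0(\psi_2)=q_k(\psi_2)q_0(\psi_1)$. Dividing by $G(k)^2$
  and passing to the limit gives $q_0(\psi_2)=0$. This contradicts unique
  continuation.
\end{proof}

We now prove Lemma~\ref{le:below}. Write $R=(H'+\kappa^2)^{-1}$ and
$\Gamma(\omega')=\sqrt uR\sqrt u$. Convergence in $\mathcal X$ implies
bounded strong convergence of the potentials, and $R\sqrt u$ is compact.
By the resolvent identity, $\Gamma$ is norm continuous on $\mathcal X$. It
is real analytic in any finite set of coordinates.

Consider the pairs $(\epsilon,U)$ of the following kind. The number
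$\epsilon>0$ is rational. The set $U\subset\mathcal X$ is a product of
open intervals with rational endpoints, all but finitely many equal to
$(-M,M)$. Finally, $\epsilon$ is not an eigenvalue of $\Gamma(\omega')$
for any $\omega'\in U$. There are countably many such pairs. By
continuity, the sets $\{\omega'\in U;\ D_\epsilon(\Gamma(\omega'))=0\}$
cover all $\omega'$ for which $\Gamma(\omega')$ is degenerate. Suppose
one of these sets has positive probability.

By Fubini's theorem, it contains a point such that, for every finite set
of coordinates, the corresponding section through that point has positive
probability. Each of these sections then has positive Lebesgue measure.
By analyticity, $D_\epsilon\circ\Gamma$ vanishes at all points of $U$ that
differ from the chosen one in finitely many coordinates. These points are
dense, so $D_\epsilon\circ\Gamma=0$ on $U$.

The degree of $p_\epsilon$ is constant on the connected set $U$. Among
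the finitely supported $\omega'\in U$, choose one for which
$\Gamma(\omega')$ has the largest number of distinct eigenvalues above
$\epsilon$. One of these eigenvalues, say $\lambda$, has an eigenspace
$\mathcal V$ of dimension at least two. By maximality, $\lambda$ does not
split under a small change of any one coordinate $\omega_k$. First order
perturbation theory~\cite{Ka} then provides constants $c_k$, $k\neq0$,
such that
\[
  q_k(R\sqrt u\,v)=-\langle v,\partial_{\omega_k}\Gamma\,v\rangle
  =c_k\|v\|^2,\qquad v\in\mathcal V.
\]
For $v\in\mathcal V$, the function $\psi=R\sqrt u\,v$ satisfies
$\sqrt u\,\psi=\lambda v$. Hence $v\mapsto\psi$ is injective,
$q_0(\psi)=\lambda^2\|v\|^2$, and $(-\Delta+W+\kappa^2)\psi=0$ with
$W=\sum_{k\neq0}\omega_ku_k-u/\lambda$. This $W$ has compact support, and
every $q_k$ is a multiple of $q_0$ on $R\sqrt u\,\mathcal V$. This
contradicts Lemma~\ref{le:far}.\qed

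\subsection{The proof of Lemma~\ref{le:s}}
Write $\Gamma(s)=\Gamma_{s,\omega'}(-\kappa^2)=\sqrt uR\sqrt u$. By
Rellich's theorem~\cite{Ka}, for $s$ near any $s_1$, the eigenvalues of
$\Gamma(s)$ near a positive eigenvalue of $\Gamma(s_1)$ are given by
finitely many real analytic functions. Any two of these are identical or
differ throughout a punctured neighborhood of $s_1$. If $\lambda(s)$ is one
of them, with normalized analytic eigenvector $v$, then $0\leq R\leq1$
gives
\begin{equation}\label{eq:log}
  |\lambda'(s)|\leq\|V_0\|_\infty\|R\sqrt u\,v\|^2
  \leq\|V_0\|_\infty\,\lambda(s).
\end{equation}

Suppose that $\Gamma(s)$ is degenerate for uncountably many $s$. Then some
$D_\epsilon(\Gamma(s))$ vanishes identically on an interval. So, on a
smaller interval, a positive analytic function $\lambda(s)$ is a multiple
eigenvalue of $\Gamma(s)$. Continue it to the largest open subinterval of
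$(-S,S)$ on which it keeps these properties. If this interval had an
endpoint $s_1\in(-S,S)$, then $\lambda$ would have a positive limit at
$s_1$, by~\eqref{eq:log}. On one side of $s_1$, it would coincide with a
repeated analytic branch at $s_1$, and so it would extend further. Thus
the interval is $(-S,S)$, and $\Gamma(0)$ is degenerate.\qed

\subsection{The proof of Lemma~\ref{le:scarce}}
Call $\lambda\neq0$ \emph{persistent} at $z$ if there are $z_n\to z$,
$z_n\neq z$, and $\lambda_n\to\lambda$ such that $\lambda_n$ is a multiple
eigenvalue of $\Gamma(z_n)$. Then $\lambda$ is a multiple eigenvalue of
$\Gamma(z)$. Let $\varrho(z)$ be the largest modulus of a persistent
eigenvalue at $z$, and $\varrho(z)=0$ if there is none.

Fix $z_0\in\Omega$ and $\delta>0$. Choose $\epsilon\in(0,\delta)$ and a
disc $\mathcal D$ around $z_0$ on which $\Gamma(z)$ has no eigenvalue of
modulus $\epsilon$. Put $p(z,\lambda)=p_\epsilon(\Gamma(z);\lambda)$. Let
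$g$ be the monic greatest common divisor of $p$ and $\partial_\lambda p$,
as polynomials in $\lambda$ over the field of meromorphic functions on
$\mathcal D$.

Euclid's algorithm involves finitely many nonzero meromorphic functions.
Outside the closed discrete set of their zeros and poles, $g(z,\cdot)$ is
the greatest common divisor of $p(z,\cdot)$ and
$\partial_\lambda p(z,\cdot)$. There, its roots are exactly the multiple
roots of $p(z,\cdot)$. The coefficients of $g$ are therefore locally
bounded, hence holomorphic on $\mathcal D$. By continuity of roots, for
\emph{every} $z\in\mathcal D$, the roots of $g(z,\cdot)$ are exactly the
persistent eigenvalues at $z$ of modulus larger than $\epsilon$.

If $g=1$, then $\max(\varrho,\delta)=\delta$ on $\mathcal D$. Otherwise,
$\max(\varrho,\delta)$ is the larger of $\delta$ and the spectral radius
of the companion matrix of $g(z,\cdot)$. The logarithm of the spectral
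radius of a holomorphic matrix is subharmonic~\cite[Section 6.4]{Ra}.
As $z_0$ is arbitrary, $\log\max(\varrho,\delta)$ is subharmonic on
$\Omega$. Letting $\delta$ decrease to $0$, we find that $\log\varrho$ is
subharmonic or identically $-\infty$.

If $\varrho\not\equiv0$, the set $\{\varrho=0\}$ is polar, so it meets
$\R$ in a Lebesgue null set~\cite[Chapter 3]{Ra}. But $\varrho$ vanishes
wherever $\Gamma$ is not degenerate. By hypothesis, then,
$\varrho\equiv0$. So $g=1$ in each of the discs above, and in such a disc
multiple eigenvalues of modulus larger than $\delta$ occur only for a
discrete set of $z$. For each $\delta=1/n$, countably many such discs
cover $\Omega$. The lemma follows.\qed

\subsection{The proof of Lemma~\ref{le:boundary}}
We use the sawtooth construction of Lusin and Privalov. Suppose the
conclusion fails. Then, for some $\delta>0$, the operator $\Gamma(E)$ has a
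multiple eigenvalue of modulus larger than $\delta$ for all $E$ in a set
of positive measure. By Egorov's theorem, this set has a compact subset
$A$ of positive measure such that
\[
  \sup_{E\in A}\ \sup_{|x-E|\leq y}\|\Gamma(x+iy)-\Gamma(E)\|\to0
  \quad\text{as }y\downarrow0.
\]
Then $\Gamma$ is continuous on $\{x+iy;\ y\geq\dist(x,A)\}$.

Take a density point $E_0\in A$, and $\epsilon\in(0,\delta)$ such that
$\Gamma(E_0)$ has no eigenvalue of modulus $\epsilon$. For $h>0$, put
$A_h=A\cap[E_0-h/2,E_0+h/2]$ and
\[
  \mathcal D=\{x+iy;\ \dist(x,A_h)<y<h\}.
\]
This is a Jordan domain bounded by a Lipschitz graph and a segment. For
$h$ small, $D_\epsilon(\Gamma(z))$ is defined and continuous on
$\overline{\mathcal D}$, and holomorphic in $\mathcal D$. It vanishes on
$A_h$, a subset of positive length of the rectifiable boundary. By the
theorem of F.~and M.~Riesz~\cite[Chapter 10]{Du}, such a function is zero.
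So $\Gamma(z)$ is degenerate for all $z\in\mathcal D$, contrary to the
hypothesis.\qed

\subsection{The proof of Proposition~\ref{pro:lattice}}
Fix a site $x$ and the potential at all other sites. Let $H_\lambda$ be
the operator whose potential at $x$ is $\lambda$. If
$H_\lambda\varphi=E\varphi$ and $H_{\lambda'}\varphi'=E\varphi'$, then
$(\lambda-\lambda')\varphi(x)\overline{\varphi'(x)}=0$. So, for each $E$,
there is at most one $\lambda$ such that $H_\lambda$ has an eigenfunction
at $E$ that does not vanish at $x$. As $E$ runs over the eigenvalues of
$H_\lambda|_{\lambda=0}$, these values form a countable set
$\mathcal C_x$, which does not depend on $V_\omega(x)$.

Suppose $H_\omega$ has a multiple eigenvalue $E$. Choose $x$ at which some
eigenfunction for $E$ does not vanish. Another nonzero eigenfunction for
$E$ does vanish at $x$, so $E$ is an eigenvalue of $H_\lambda$ for every
$\lambda$. Thus $V_\omega(x)\in\mathcal C_x$. For each $x$, this has
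probability zero.\qed

\end{document}
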